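\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\iid}{Id}
\DeclareMathOperator{\MD}{MD}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Conical points on Lipschitz free boundaries\\ in the fully nonlinear obstacle problem}
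\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the obstacle problem
\[
F(D^2u)=\chi_{\{u>0\}},\qquad u\ge 0,
\]
for uniformly elliptic operators $F$. If $F$ is convex, the free boundary is $C^1$ near every point at which the coincidence set has positive density. We show that without convexity this fails already in dimension three. Given a round cone in $\R^3$, we construct a smooth uniformly elliptic $F$ and a $C^{1,1}$ solution whose free boundary is a Lipschitz graph, arbitrarily close to the cone, and analytic except at its vertex. Thus in every dimension $n\ge3$ Caffarelli's alternative fails, Lipschitz free boundaries need not be $C^1$, and blow-ups need not be convex, homogeneous, or unique.
\end{abstract}

\section{Introduction}

The regularity theory for the classical obstacle problem
\begin{equation}\label{eq:lap}
\Delta u=\chi_{\{u>0\}},\qquad u\ge0,
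\end{equation}
rests on an alternative discovered by Caffarelli \cite{C77,C98}. At a free boundary point, either the coincidence set $\{u=0\}$ has density zero, or the free boundary is a $C^1$ hypersurface nearby. In the second case it is analytic \cite{KN}. The free boundary may therefore have cusps \cite{Sch}, but it never has corners or conical points, and a Lipschitz free boundary is smooth. Monotonicity formulas show in addition that blow-ups are homogeneous \cite{W} and extend the alternative to solutions which change sign \cite{CKS}.

The fully nonlinear problem
\begin{equation}\label{eq:main}
F(D^2u)=\chi_{\{u>0\}},\qquad u\ge0,
\end{equation}
is well understood when $F$ is convex. The alternative was proved by Lee \cite{L}, and the singular set was analyzed by Savin and Yu \cite{SY}. Figalli and Shahgholian \cite{FS} treated a general class of obstacle-type problems, and Indrei and Minne \cite{IM} allowed the operator and the right-hand side to depend on the point. These two papers show, again for convex $F$, that the free boundary is $C^1$ if the coincidence set is uniformly thick. In particular Lipschitz free boundaries are $C^1$. Convexity enters through the fact that pure second derivatives of $u$ are supersolutions of the linearized equation, which forces blow-ups to be convex.

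It is natural to ask whether this hypothesis is more than a feature of the method. Lee and Park \cite{LP} obtained free boundary regularity for a special class of nonconvex operators, and Cao and Li \cite{CL} studied global solutions for concave $F$ under the assumption that the solution is convex. Zahl \cite{Z} recently proved that flat free boundaries are smooth for every smooth uniformly elliptic $F$, and remarked that there was no evidence for convexity being the natural assumption. Moreover, in two-phase problems of Bernoulli type, Lipschitz free boundaries are $C^{1,\alpha}$ without any convexity of the operator \cite{Fe}.

Our main result, Theorem \ref{thm:main}, shows that convexity cannot be dropped, even in $\R^3$ and even if the solution is $C^{1,1}$ and the free boundary is a Lipschitz graph. Up to an arbitrarily small error, every round convex cone is the coincidence set of a global solution of \eqref{eq:main} for some smooth uniformly elliptic $F$. The solution is invariant under a discrete group of quadratic rescalings, but it is not homogeneous. Consequently the alternative and the thickness theorems of \cite{FS,IM} fail for general operators in all dimensions $n\ge3$, and there is no monotonicity formula which makes blow-ups homogeneous, see Corollary \ref{cor:main}.

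We build the solution first and the operator afterwards. As in the work of Nadirashvili and Vl\u adu\c t \cite{NV07}, a function solves some uniformly elliptic equation if the differences of its Hessians are uniformly indefinite. We start from a self-similar profile $w$ with this property which vanishes to second order on a line. After adding a paraboloid we obtain a solution of an equation of the form \eqref{eq:main} whose coincidence set is that line. In \S\ref{sec:fb} we open half of the line into a solid cone by solving the classical problem \eqref{eq:lap} in a thin conical neighborhood. The difficulty is that this is not a small perturbation in $C^2$. The new Hessians fill out a large set, reaching the rank-one matrices on the free boundary, and each of them has to be compared with the Hessian of $w$ at every point of space. We achieve this with a pointwise inequality for $w$ which does not involve the components of the Hessian in which the large change takes place.

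The profile is constructed in \S\ref{sec:profile}. The singular solutions of \cite{NV07,NTV} are homogeneous and live in dimension at least five, while homogeneous solutions of degree two in $\R^3$ are polynomials \cite{HNY}. We proceed instead by iterating a compactly supported modification of the cubic $x_1x_2x_3$. The modification is produced by a partial Legendre transform. The idea of creating large Hessians by a Legendre transform comes from the singular solutions of the special Lagrangian equation in \cite{NV10,WY,MS}. For linear equations, the flexibility of dimension three goes back to Safonov \cite{Saf}; see also \cite{LST}.

\subsection{Setup}\label{sec:setup}

Let $\cS$ be the space of symmetric $3\times3$ matrices with the operator norm. We impose the following conditions on $F:\cS\to\R$, and use the same names in higher dimensions.
\begin{description}
\item[(H1)] $F(0)=0$.
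\item[(H2)] There are constants $0<\lambda_0\le\lambda_1$ such that
\[
\cP^-(M-N)\le F(M)-F(N)\le \cP^+(M-N)\qquad\forall M,N\in\cS,
\]
where $\cP^-(M)$ and $\cP^+(M)$ are the infimum and the supremum of $\tr AM$ over $\lambda_0\iid\le A\le\lambda_1\iid$.
\end{description}
For $F\in C^1$, (H2) means that $\lambda_0\iid\le DF\le\lambda_1\iid$.

Points of $\R^3$ are written $X=(x,y)$ with $x=(x_1,x_2)\in\R^2\cong\mathbb C$, and the line $\{x=0\}$ is called the \emph{axis}. For $s>0$ let $\cC_s=\{|x|<s|y|\}$ and $\cC_s^+=\cC_s\cap\{y>0\}$. We fix a smooth function $0\le\varphi\le1$ with $\varphi=1$ on $[0,1]$ and $\varphi=0$ on $[2,\infty)$. We write $M\in\cS$ in block form and set
\[
M=\begin{pmatrix}A&b\\ b^T&d\end{pmatrix},\qquad \fd(M)=|b|^2-d\,\tr A,\qquad \mu(M)=\min\{\lambda_{\max}(M),-\lambda_{\min}(M)\}.
\]
The function $\mu$ is $1$-Lipschitz, and $M$ is \emph{indefinite} if $\mu(M)>0$. If $\tr M=0$, then $\mu(M)\ge|M|/2$. A semidefinite matrix satisfies $b_i^2\le dA_{ii}$, and hence
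\begin{equation}\label{eq:d}
\fd(M)>0\quad\Longrightarrow\quad M\text{ is indefinite}.
\end{equation}

Let $u$ be smooth near a set $E$. We use three notions.
\begin{itemize}
\item $u$ is \emph{admissible} on $E$ if $D^2u(X)-D^2u(Y)$ and $\partial_eD^2u(X)$ are indefinite for all $X\neq Y$ in $E$ and all $e\neq0$.
\item $u$ is \emph{axial} if it is even in $x$, and $u=\Delta_xu=0$ on the axis.
\item $u$ is \emph{strongly admissible} on $E$ if it is axial and admissible on $E$, and $\fd(D^2u)\ge c|x|^2$ on $E$ for some $c>0$.
\end{itemize}
The basic examples are the following. Let $q=\frac12(x_1^2-x_2^2)$, and for a smooth complex-valued function $\gamma$ on an interval $I$ put
\begin{equation}\label{eq:model}
W_\gamma(x,y)=\tfrac12\re\big(\overline{\gamma(y)}\,x^2\big)=\re\gamma(y)\,q(x)+\im\gamma(y)\,x_1x_2 .
\end{equation}
The blocks of $D^2W_\gamma$ are $A=J_\gamma$ and $b=J_{\gamma'}x$, where $J_z=\left(\begin{smallmatrix}\re z&\im z\\ \im z&-\re z\end{smallmatrix}\right)$. A semidefinite matrix with $\tr A=0$ has $A=0$ and $b=0$. It follows that $W_\gamma$ is admissible on $\R^2\times I$ if $\gamma$ is injective and $\gamma'\ne0$. Moreover $\fd(D^2W_\gamma)=|\gamma'|^2|x|^2$. By Taylor's formula, every axial function equals $W_\gamma+O(|x|^4)$ near the axis for some $\gamma$.

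\begin{lem}[Stability]\label{lem:stab}
Let $u$ be admissible on a compact set $E$. Then $\mu(D^2u(X)-D^2u(Y))\ge c|X-Y|$ on $E$ for some $c>0$, and every function sufficiently close to $u$ in $C^3$ near $E$ is admissible on $E$. If $u$ is strongly admissible on $E$, then so is every axial function sufficiently close to $u$ in $C^4$ near $E$.
\end{lem}

\begin{proof}
Let $u_j\to u$ in $C^3$ and $X_j\ne Y_j$ in $E$. A subsequence of $(D^2u_j(X_j)-D^2u_j(Y_j))/|X_j-Y_j|$ converges either to a positive multiple of $D^2u(X)-D^2u(Y)$ with $X\ne Y$, or to $\partial_eD^2u(X)$ with $|e|=1$. Both are indefinite. This and the continuity of $\mu$ give the first two claims. If $\phi$ is axial, then $\phi_y$ and $\phi_{yy}$ vanish to second order on the axis. The blocks of $D^2\phi$ therefore satisfy $|b|\le C\|\phi\|_{C^3}|x|$ and $|d|\le C\|\phi\|_{C^4}|x|^2$, which gives the last claim.
\end{proof}

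\begin{rem}\label{rem:quot}
Let $\rho\in(0,1)$. We call $u$ \emph{self-similar} if $u(\rho X)=\rho^2u(X)$. The Hessian of a smooth self-similar function on $\R^3\setminus\{0\}$ is defined on the compact manifold $\mathbb T_\rho=(\R^3\setminus\{0\})/(X\sim\rho X)$. Admissibility on $\mathbb T_\rho$ has the obvious meaning, and the first two claims of Lemma \ref{lem:stab} hold there with the same proof. In that case $D^2u$ embeds $\mathbb T_\rho$ into $\cS$.
\end{rem}

\section{Singular free boundaries}\label{sec:fb}

This section is devoted to our main result.

\begin{thm}\label{thm:main}
Let $0<L_1<L_2$. There exist an operator $F\in C^\infty(\cS)$ satisfying {\rm(H1)--(H2)}, a number $\rho\in(0,1)$, and a nonnegative function $u\in C^{1,1}(\R^3)$, smooth in $\{u>0\}$, such that
\[
F(D^2u)=\chi_{\{u>0\}}\quad\text{a.e. in }\R^3,\qquad u(\rho X)=\rho^2u(X),\qquad \{u=0\}=\{y\ge g(x)\}.
\]
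Here $g:\R^2\to\R$ is Lipschitz with constant at most $L_2$, and
\[
L_1|x|\le g(x)\le L_2|x|.
\]
The function $g$ is real analytic in $\R^2\setminus\{0\}$ and is not positively homogeneous.
\end{thm}

Recall from \cite{FS,IM} the thickness function $\delta_r(u,X)=\MD(\{u=0\}\cap B_r(X))/r$, where $\MD(E)$ is the least width of a slab containing $E$.

\begin{cor}\label{cor:main}
Let $n\ge3$. There exist a smooth operator $F$ satisfying {\rm(H1)--(H2)} and a solution $u\in C^{1,1}(\R^n)$ of \eqref{eq:main} with the following properties.
\begin{enumerate}
\item[(i)] The free boundary is a Lipschitz graph, and $\delta_r(u,X)\ge c>0$ for all $r>0$ and all free boundary points $X$.
\item[(ii)] The origin is a free boundary point at which $\{u=0\}$ has positive lower density, but the free boundary has no tangent plane there.
\item[(iii)] The blow-up of $u$ at the origin is not unique, and no blow-up there is homogeneous or convex.
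\end{enumerate}
\end{cor}

\begin{proof}
Let $n=3$. Then (i) and (ii) follow from the properties of $g$. The blow-ups at the origin are the functions $s^{-2}u(sX)$ with $\rho\le s\le1$. If they coincided, or if one of them were homogeneous, then $\{u=0\}$ would be a cone. The same would hold if one of them were convex, since a convex set which contains $0$ and is invariant under $X\mapsto\rho^{\pm1}X$ is a cone. But $g$ is not homogeneous. For $n>3$, regard $u$ as independent of the additional variables, and add the corresponding pure second derivatives to $F$.
\end{proof}

The proof of Theorem \ref{thm:main} uses the following profile, which is constructed in \S\ref{sec:profile}.

\begin{prop}\label{prop:profile}
There exist $\rho\in(0,1)$, $c_0>0$, and an axial self-similar function $w\in C^\infty(\R^3\setminus\{0\})$ which is admissible on $\mathbb T_\rho$ and satisfies
\begin{equation}\label{eq:dw}
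\fd(D^2w)\ge c_0\frac{|x|^2}{|X|^2}.
\end{equation}
\end{prop}

Near the axis we have $w=W_\gamma+O(|x|^4/y^2)$, where $\gamma(\rho y)=\gamma(y)$. By \eqref{eq:dw}, $\gamma'\neq0$. Note also that $|w|\le C|x|^2$, and that the smooth function $\Delta w$ vanishes to second order on the axis.

\medskip
\noindent{\bf Standing assumptions:} We fix $r\in(1,2)$ with $(r^2-1)/(2\log r)<L_2/L_1$, and put $a=rL_1/L_2$. Then
\begin{equation}\label{eq:r}
0<a<r,\qquad \frac a2\Big(r-\frac1r\Big)<\log r .
\end{equation}
Next we fix a small $\sigma>0$, depending on $w$, $r$, and $a$, and set
\[
u_0=\tfrac14|x|^2+\sigma w,\qquad k(y)=-2\sigma\gamma(y).
\]
For now we require that $u_0\ge|x|^2/8$ and $|k|\le(r-1)/4$; one more smallness condition appears in Lemma \ref{lem:shape}. Finally, $\delta>0$ is a parameter tending to zero, and
\[
\eps=\delta^{7/4},\qquad\text{so that}\qquad \delta^2|\log\delta|=o(\eps),\qquad \eps^2|\log\delta|=o(\delta^3).
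\]
Constants do not depend on $\delta$. By self-similarity it is enough to prove estimates in thin cones for $\rho\le|y|\le1$, and there we omit powers of $|y|$.

We use the following standard facts about \eqref{eq:lap}, see \cite{C98,PSU}. The Dirichlet problem is solvable in bounded convex domains for continuous nonnegative data. Solutions satisfy interior $C^{1,1}$ estimates. They are non-degenerate, in the sense that $\sup_{B_s(X)}u\ge s^2/6$ if $u(X)>0$. Lastly, a Lipschitz free boundary is analytic \cite{C77,KN}.

\subsection{Opening the coincidence set}

We first recall the planar solutions whose coincidence set is an ellipse. For $k\in\mathbb C$ with $|k|\le1/2$, the map $\xi=\zeta+k/\zeta$ takes $\{|\zeta|>1\}$ conformally onto the complement of a closed ellipse $E_k$ with semi-axes $1\pm|k|$. Distinct values of $k$ give distinct ellipses. Let $V_k=0$ on $E_k$, and outside $E_k$ let
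\begin{equation}\label{eq:V}
V_k(\xi)=\frac14|\xi|^2-\frac14\re(\bar k\xi^2)-\frac{1-|k|^2}{4}\Big(1+2\log|\zeta|+\re\frac{k}{\zeta^2}\Big).
\end{equation}
Then $4\partial_\xi V_k=\bar\xi-1/\zeta-\bar k\zeta$, and both $V_k$ and $\nabla V_k$ vanish on $\partial E_k$. Hence $V_k(\xi)$ is locally $C^{1,1}$ jointly in $(\xi,k)$, and $\Delta V_k=1$ outside $E_k$. There we also have
\begin{equation}\label{eq:euler}
\xi\cdot\nabla V_k-2V_k=(1-|k|^2)\log|\zeta|,
\end{equation}
because both sides are harmonic, vanish on $\partial E_k$, and differ by a bounded function. In particular $V_k/|\xi|^2$ is positive and increasing along rays outside $E_k$.

In $\cC_{4\delta}$ define
\[
U=\begin{cases}(\eps y)^2\,V_{k(y)}\big(x/(\eps y)\big)&\text{if }y>0,\\[2pt]
\frac14|x|^2+\sigma W_\gamma+\eps^2y^2&\text{if }y<0,\end{cases}
\qquad\qquad \psi=-\frac{\sigma}{12}|x|^2W_{\gamma''} .
\]
Both functions are self-similar, and $|\psi|\le C|x|^4$. With $r'=(1+r)/2$ we have
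\begin{equation}\label{eq:Upos}
U\ge c|x|^2\quad\text{outside }\cC_{r'\eps},\qquad\qquad U\ge c|x|^2+\eps^2y^2\quad\text{for }y<0.
\end{equation}
Write $U=\frac14|x|^2+\sigma W_\gamma+Z$. By \eqref{eq:V},
\begin{equation}\label{eq:Z}
|Z|+|Z_y|+|Z_{yy}|\le C\eps^2\log\big(2+|x|/\eps\big).
\end{equation}
Since $\Delta_xU=\chi_{\{U>0\}}$, $\Delta_x\psi=-\sigma W_{\gamma''}$, and $|\psi_{yy}|\le C\delta^4$, it follows that
\begin{equation}\label{eq:approx}
\big|\Delta(U+\psi)-\chi_{\{U>0\}}\big|\le \tau:=C\eps^2|\log\delta|\qquad\text{a.e. in }\cC_{4\delta}.
\end{equation}

\begin{lem}\label{lem:v}
For small $\delta$ there is a self-similar solution $v$ of \eqref{eq:lap} in $\cC_{4\delta}$ with
\begin{equation}\label{eq:close}
|v-U-\psi|\le 25\,\tau\delta^2y^2=o(\eps^3)\,y^2 .
\end{equation}
It is positive for $y<0$ and outside $\cC_{r'\eps}$, and
\begin{equation}\label{eq:grad}
|\nabla(v-U-\psi)|=o(\eps^2)\qquad\text{in }\cC_{3\delta}\setminus\cC_{r\eps}.
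\end{equation}
\end{lem}

\begin{proof}
Let $\tilde U=U+\psi$ and $\Theta=\tau(25\delta^2y^2-|x|^2)$. In $\cC_{4\delta}$ we have $\Theta\ge9\tau\delta^2y^2$ and $\Delta\Theta\le-3\tau$. In $\cC_{2\eps}$ we have $|\psi|\le C\eps^4y^2<\Theta$, and outside $\cC_{2\eps}$ we have $|\psi|<U$ by \eqref{eq:Upos}. Thus $\tilde U+\Theta\ge0$ everywhere, and $\tilde U-\Theta\le0$ on $\{U=0\}$.

Let $v_R$ solve \eqref{eq:lap} in each half of $\cC_{4\delta}\cap\{|y|<R\}$ with boundary data $\tilde U^+$. On the set $\{v_R>\tilde U+\Theta\}$ we have $v_R>0$, so $\Delta v_R=1\ge\Delta(\tilde U+\Theta)$. On the set $\{v_R<\tilde U-\Theta\}$ we have $U>0$, so $\Delta(\tilde U-\Theta)\ge1\ge\Delta v_R$. By the maximum principle both sets are empty, that is, $|v_R-\tilde U|\le\Theta$.

For $R'>R$ the function $|v_R-v_{R'}|$ is subharmonic and vanishes on the lateral boundary. Comparison with the positive harmonic function $2|y|^3-3|y||x|^2$ gives $|v_R-v_{R'}|\le CR^{-1}|y|^3$. Hence $v_R$ converges locally uniformly as $R\to\infty$ to a solution $v$ satisfying \eqref{eq:close}. The limit is self-similar because $\rho^{-2}v_{\rho R}(\rho X)=v_R(X)$.

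Positivity follows from \eqref{eq:Upos} and \eqref{eq:close}. Outside $\cC_{r'\eps}$ we thus have $|\Delta(v-\tilde U)|\le\tau$. The interior gradient estimate in balls of radius $c|x|$ gives $|\nabla(v-\tilde U)|\le o(\eps^3)/|x|+C\tau|x|$ in $\cC_{3\delta}\setminus\cC_{r\eps}$, which is \eqref{eq:grad}.
\end{proof}

For every vector $e$, the function $(\partial_ev)^+$ is subharmonic, since it is continuous and is harmonic where it is positive. The quotient $(\partial_ev)^+/|y|$ is invariant under $X\mapsto\rho X$, so it has a maximum $m$ on $\overline{\cC}_{r\eps}^{\,+}\setminus\{0\}$. The strong maximum principle for $(\partial_ev)^+-m|y|$ shows that $m$ is attained on the boundary. The same holds in the lower half of the cone. Therefore, in each half,
\begin{equation}\label{eq:mp}
\sup_{\cC_{r\eps}}\frac{(\partial_ev)^+}{|y|}=\sup_{\partial\cC_{r\eps}\setminus\{0\}}\frac{(\partial_ev)^+}{|y|}.
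\end{equation}
We will also use the rescalings
\begin{equation}\label{eq:vbar}
\bar v(\xi,t)=(\eps y_0)^{-2}\,v(\eps y_0\xi,\;y_0+\eps y_0t),\qquad y_0>0 .
\end{equation}
They solve \eqref{eq:lap} in $B_{10}$. By \eqref{eq:close} and the $C^{1,1}$ estimate, $\bar v-V_{k(y_0)}(\xi)\to0$ in $C^1(B_8)$ as $\delta\to0$, uniformly in $y_0$.

\begin{lem}[Shape of the coincidence set]\label{lem:shape}
If $\sigma$ is small and then $\delta$ is small, the set $\Lambda=\{v=0\}\cup\{0\}$ has the form $\{y\ge g_0(x)\}$. The function $g_0$ is Lipschitz with constant at most $1/(a\eps)$, and $g_0(0)=0$, $g_0(x)\ge|x|/(r\eps)$. It is analytic away from the origin and is not positively homogeneous.
\end{lem}

\begin{proof}
On $\partial\cC^+_{r\eps}$ let $\xi=x/(\eps y)$, so that $|\xi|=r$. Since $|k|+|yk'|\le C\sigma$, formulas \eqref{eq:V} and \eqref{eq:euler} give
\[
U_y=\eps^2y\big(-\log r+O(\sigma)\big),\qquad |\nabla_xU|=\eps y\Big(\frac12\Big(r-\frac1r\Big)+O(\sigma)\Big).
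\]
Also $|\nabla\psi|\le C\eps^3$ there. By \eqref{eq:r} and \eqref{eq:grad} we can fix $\sigma$ so that, for small $\delta$, we have $\partial_ev\le0$ on $\partial\cC_{r\eps}^+$ for every $e$ in the cone $K=\{|x|\le a\eps y\}$. By \eqref{eq:mp} the same inequality holds in $\cC_{r\eps}^+$. Now $\Lambda\subset\cC_{r\eps}^+\cup\{0\}$, and this set is mapped into itself by translations in $K$. Hence $\Lambda+K\subset\Lambda$. This gives the function $g_0$ and its bounds. Away from the origin $\partial\Lambda$ is a Lipschitz free boundary for \eqref{eq:lap}, so $g_0$ is analytic there.

Since $\gamma'\ne0$, there are $y_1,y_2>0$ and an interior point $\xi$ of $E_{k(y_1)}$ which is not in $E_{k(y_2)}$. By the convergence of \eqref{eq:vbar} and non-degeneracy, for small $\delta$ the point $y_1(\eps\xi,1)$ belongs to $\Lambda$ and the point $y_2(\eps\xi,1)$ does not. Thus $\Lambda$ is not a cone.
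\end{proof}

The next lemma says that the last column of $D^2v$ stays small up to the free boundary, and that $v$ is close to $u_0$ in $C^3$ away from the coincidence set.

\begin{lem}[Hessian estimates]\label{lem:hess}
For small $\delta$,
\begin{equation}\label{eq:column}
|\nabla v_y|\le C(|x|+\eps)\qquad\text{in }\cC_{2\delta}\cap\{v>0\}.
\end{equation}
Moreover, for every fixed $\theta\in(0,1)$ and $0\le j\le3$,
\begin{equation}\label{eq:C3}
|D^j(v-u_0)|=o(\delta^{3-j})\qquad\text{in }\cC_{2\delta}\setminus\cC_{\theta\delta/2}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:Z} and \eqref{eq:close} we have $|v-u_0|\le C\eps^2|\log\delta|+C\delta^4=o(\delta^3)$ in $\cC_{4\delta}$. Where $v>0$ we have $\Delta(v-u_0)=-\sigma\Delta w$, and $|D^j\Delta w|\le C\delta^{2-j}$ for $j\le2$. Interior estimates in balls of radius $c\theta\delta$ give \eqref{eq:C3}.

By \eqref{eq:Z} and \eqref{eq:grad} we have $|v_y|\le C|x|^2$ in $\cC_{3\delta}\setminus\cC_{r\eps}$. Together with \eqref{eq:mp} this yields
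\[
|v_y|\le C(|x|^2+\eps^2)\qquad\text{in }\cC_{3\delta}.
\]
If $y<0$ or $|x|\ge3\eps y$, then $v_y$ is harmonic in a ball of radius $c(|x|+\eps)$ around the point, and \eqref{eq:column} follows.

It remains to prove that the rescalings \eqref{eq:vbar} satisfy $|\nabla\bar v_t|\le C\eps$ in $B_4\cap\{\bar v>0\}$. We know that $|\bar v_t|\le C\eps$ in $B_8$. The function $f=\xi\cdot\nabla_\xi\bar v+t\bar v_t-2\bar v$ is harmonic in $\{\bar v>0\}$, is uniformly Lipschitz in $B_8$, and vanishes on $\{\bar v=0\}$. By \eqref{eq:euler} and the $C^1$ convergence of $\bar v$, there is a constant $C_1$ with $C_1f-\bar v\ge-o(1)$ in $B_8$. Hence, for a small constant $c_1$,
\[
f^\pm:=C_1f\pm\frac{c_1}{\eps}\bar v_t-\bar v\ge-\frac1{12}\qquad\text{in }B_8 .
\]
We now use Caffarelli's comparison argument, cf.\ \cite[\S3.2]{IM}. Suppose $f^\pm(X_0)<0$ at some $X_0\in B_7$. Then $\bar v(X_0)>0$. The function $f^\pm+|X-X_0|^2/6$ is harmonic in $B_1(X_0)\cap\{\bar v>0\}$ and nonnegative on the boundary of this set, which is a contradiction. Therefore
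\[
|\bar v_t|\le C\eps f\le C\eps\dist(\cdot,\{\bar v=0\})\qquad\text{in }B_7 .
\]
The gradient estimate for the harmonic function $\bar v_t$, in balls of radius $\min\{1,\dist(\cdot,\{\bar v=0\})\}$, concludes the proof.
\end{proof}

\subsection{Construction of the operator}

We glue $v$ to $u_0$ by setting
\begin{equation}\label{eq:u}
u=u_0+\varphi\Big(\frac{|x|}{\delta|y|}\Big)(v-u_0)\quad\text{in }\cC_{2\delta},\qquad u=u_0\quad\text{elsewhere},\qquad u(0)=0.
\end{equation}
The function $u$ is nonnegative and self-similar, $\{u=0\}=\Lambda$, and $u$ is smooth in $\{u>0\}$. It is locally $C^{1,1}$ away from the origin, so by self-similarity $D^2u$ is bounded and $u\in C^{1,1}(\R^3)$. Let $M_*=\diag(\frac12,\frac12,0)$.

\begin{lem}\label{lem:H}
For small $\delta$ there is a compact set $\cH\subset\cS$, containing $M_*$ and $D^2u(\{u>0\})$, with the following properties.
\begin{enumerate}
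\item[(a)] $\mu(M-N)\ge c|M-N|$ for all $M,N\in\cH$, where $c>0$ may depend on $\delta$.
\item[(b)] Near each of its points, $\cH$ is contained in a smooth submanifold of $\cS$ whose nonzero tangent vectors are indefinite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta\in(0,1)$ be a small number, which is chosen below before $\delta$. By \eqref{eq:C3}, the self-similar function
\[
\phi=\Big(1-\varphi\Big(\frac{2|x|}{\theta\delta|y|}\Big)\Big)(u-u_0),
\]
extended by zero outside $\cC_{2\delta}$, tends to $0$ in $C^3_{\rm loc}(\R^3\setminus\{0\})$. By Remark \ref{rem:quot}, $\sigma w+\phi$ is admissible on $\mathbb T_\rho$ for small $\delta$. Thus
\[
\mathcal M=M_*+D^2(\sigma w+\phi)(\mathbb T_\rho)
\]
is a compact embedded manifold which satisfies (a) and has indefinite tangent vectors. It contains $D^2u(X)$ for all $X\notin\cC_{\theta\delta}$, $X\neq0$.

In $\cC_\delta\cap\{u>0\}$ we have $\Delta u=1$. By \eqref{eq:column}, the Hessians of $u$ in $\cC_{\theta\delta}\cap\{u>0\}$ lie in the compact set
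\[
\mathcal I=\big\{M\in\cS:\ \tr M=1,\ \ |b|+|d|\le C_2\theta\delta,\ \ |M|\le1+\|D^2u\|_{L^\infty}\big\},
\]
where $C_2$ does not depend on $\theta$, provided $\eps\le\theta\delta$. Note that $M_*\in\mathcal I$. Define the compact sets
\[
\cH=\mathcal I\cup\{D^2u(X):X\notin\cC_{\theta\delta},\ X\neq0\},\qquad \mathcal O=\{D^2u(Y):Y\notin\cC_\delta,\ Y\ne0\}.
\]
Then $\cH\subset\mathcal I\cup\mathcal M$ and $\mathcal O\subset\mathcal M$, and $\cH\setminus\mathcal O$ lies in the hyperplane $\{\tr M=1\}$.

We claim that $N-M$ is indefinite whenever $N\in\mathcal O$ and $M\in\mathcal I$. Let $N=D^2u(Y)$ with $Y=(x,y)\notin\cC_\delta$, and put $s=|x|/|Y|\ge\delta/2$. By \eqref{eq:C3},
\[
N-M=\sigma D^2w(Y)+(M_*-M)+o(\delta).
\]
Since $w$ is axial, the blocks of $\sigma D^2w(Y)$ satisfy $|b|+|d|+|\tr A|\le Cs$. The matrix $M_*-M$ need not be small. However, it is traceless, so its blocks satisfy $|b|+|d|+|\tr A|\le2C_2\theta\delta$, and $\fd$ depends on $A$ only through $\tr A$. By \eqref{eq:dw},
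\[
\fd(N-M)\ge\big(\sigma^2c_0-C\theta-o(1)\big)s^2>0
\]
if $\theta$ is small and then $\delta$ is small. The claim follows from \eqref{eq:d}.

Now consider two elements of $\cH$. Either both lie in $\{\tr M=1\}$, or both lie in $\mathcal M$, or one lies in $\mathcal O$ and the other in $\mathcal I$. Inequality (a) is known in the first two cases, and in the third it follows from the claim by compactness. The claim also shows that $\mathcal O\cap\mathcal I=\emptyset$. Hence $\cH$ is contained in $\mathcal M$ near each point of $\mathcal O$, and in $\{\tr M=1\}$ near each of its other points. This proves (b).
\end{proof}

The following is a version of the extension lemma in \cite{NV07}.

\begin{lem}\label{lem:ext}
Let $\cH\subset\cS$ be a nonempty compact set with properties {\rm(a)} and {\rm(b)} of Lemma \ref{lem:H}. Then there is $F_0\in C^\infty(\cS)$ which satisfies {\rm(H2)} and vanishes on $\cH$.
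\end{lem}

\begin{proof}
Let $M\in\cH$. The tangent space at $M$ given by (b) does not meet the compact convex set $\{N\ge0,\ \tr N=1\}$. By separation, it is orthogonal to a positive definite matrix. Hence near $M$ there is a smooth function with positive definite gradient which vanishes on $\cH$. Combining finitely many such functions by a partition of unity, we obtain a smooth function $G$ near $\cH$ such that $G=0$ and $DG>0$ on $\cH$.

Choose $s,\lambda_0,\lambda_1>0$ such that $\lambda_0\iid\le DG\le\lambda_1\iid$ in the $2s$-neighborhood of $\cH$. Since $\cP^-(M)\le-\lambda_1\mu(M)+2\lambda_0|M|$ for indefinite $M$, by (a) we may increase $\lambda_1$ so that $\cP^-(M-N)\le-|M-N|$ for $M,N\in\cH$. Let $\mathcal N$ be the closed $t$-neighborhood of $\cH$, with $t\ll s$. Then
\[
\cP^-(M-N)\le G(M)-G(N)\qquad\forall M,N\in\mathcal N.
\]
Indeed, if $|M-N|\le s$ this follows by integrating along the segment. Otherwise the left-hand side is at most $-s+Ct$ and the right-hand side is at least $-Ct$. Consequently
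\[
F_1(M)=\sup_{N\in\mathcal N}\big(G(N)+\cP^-(M-N)\big)
\]
satisfies (H2) and agrees with $G$ on $\mathcal N$. Let $\omega$ be a smooth cutoff supported in the interior of $\mathcal N$ and equal to $1$ on $\cH$, and let $\tilde F_1$ be a mollification of $F_1$. The function $F_0=\omega F_1+(1-\omega)\tilde F_1$ is smooth and vanishes on $\cH$. Its gradient is a convex combination of $DF_1$ and $D\tilde F_1$, plus the term $(F_1-\tilde F_1)D\omega$. This term is smaller than $\lambda_0/2$ if the mollification is fine enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be given by \eqref{eq:u}, and let $F_0$ be given by Lemmas \ref{lem:H} and \ref{lem:ext}. By ellipticity $F_0(0)<F_0(M_*)=0$. The operator $F=1+F_0/|F_0(0)|$ is smooth, satisfies (H1)--(H2), and equals $1$ on $\cH$. Since $D^2u=0$ a.e.\ in $\{u=0\}$, the function $u$ solves \eqref{eq:main}. Its coincidence set is described by Lemma \ref{lem:shape}.

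It remains to rescale the vertical variable. Let $\beta=L_1r\eps$ and $D=\diag(1,1,\beta)$. Replace $u$ by $u(x,y/\beta)$ and $F$ by $M\mapsto F(DMD)$. The new coincidence set is $\{y\ge g(x)\}$ with $g=\beta g_0$. Then $g\ge L_1|x|$, and the Lipschitz constant of $g$ is at most $L_1r/a=L_2$.
\end{proof}

\begin{rem}
The number $L_2$ may be arbitrarily small. This is consistent with \cite{Z}, where the required flatness depends on the operator. One may also open both halves of the axis, by using the first formula for $U$ with $\eps|y|$ in place of $\eps y$ for all $y\neq0$. The coincidence set then contains a double cone of any prescribed aperture, so its lower density at the singular point can be arbitrarily close to $1$.
\end{rem}

\begin{rem}
Regarded as a function of space and time, $u$ solves $F(D^2u)-\partial_tu=\chi_{\{u>0\}}$, and its time slices are uniformly thick. Thus convexity cannot be removed from the parabolic free boundary theory of \cite[\S4]{IM} either. Our construction does not produce a concave operator, and we make no claim about that class.
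\end{rem}

\section{Construction of the profile}\label{sec:profile}

In this section we prove Proposition \ref{prop:profile}. We write
\[
P=y\,x_1x_2,\qquad J=D^2q=\diag(1,-1,0),
\]
and call a matrix $M$ \emph{steep} if $M_{11}\ge1$ and $M_{22}\le-1$. We first modify $P$ in a ball so that a magnified copy of $P$ appears near the origin. Iterating this gives a function whose Hessian drifts in the direction $J$ as $X\to0$. Finally we bend the drift into a large circle, which makes the Hessian bounded and the function self-similar. The notation of \S\ref{sec:fb} is not used here.

\subsection{The partial Legendre transform}

Throughout this subsection and the next, $\gamma(y)=(1+iy)/(1+y^2)$. Since $J_z^{-1}=J_{z/|z|^2}$, the Legendre transform of $W_\gamma(p,y)$ in the variable $p\in\R^2$ is $W_{1+iy}=q+P$.

\begin{lem}\label{lem:leg}
Let $v(p,y)$ be a smooth axial function on $\R^3$ with $\det D_p^2v<0$, and assume that $v=W_\gamma$ outside a compact set $D'$. Then $\Psi(p,y)=(\nabla_pv,y)$ is a diffeomorphism of $\R^3$, and the formula $v^*\circ\Psi=p\cdot\nabla_pv-v$ defines a smooth axial function with $v^*=q+P$ outside $\Psi(D')$. If $v$ is strongly admissible on a compact set $E$, then $v^*$ is strongly admissible on $\Psi(E)$.
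\end{lem}

\begin{proof}
For each $y$ the map $\nabla_pv(\cdot,y)$ is a proper local diffeomorphism of $\R^2$, hence a diffeomorphism. It is odd, so $\Psi$ preserves the axis. Differentiating, we find $D^2v^*\circ\Psi=\cT(D^2v)$, where
\begin{equation}\label{eq:T}
\cT\begin{pmatrix}A&b\\ b^T&d\end{pmatrix}=\begin{pmatrix}A^{-1}&-A^{-1}b\\ -b^TA^{-1}&b^TA^{-1}b-d\end{pmatrix}.
\end{equation}
The inverse of a traceless $2\times2$ matrix is traceless, so $v^*$ is axial.

The map $\cT$ is an involution of the set $\{\det A<0\}$. Its differential has the form $\dot M\mapsto-L^T\dot ML$, where $L$ is the invertible map $L(x,y)=(A^{-1}(x-by),y)$. Hence the differential preserves indefiniteness. Next let $M\ge N$ both lie in $\{\det A<0\}$. By monotonicity of the eigenvalues of $A$, the segment between them lies in this set too. Integrating along it gives $\cT(M)\le\cT(N)$. As $\cT$ is an involution, $M-N$ is indefinite if and only if $\cT(M)-\cT(N)$ is. Thus admissibility is preserved.

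Finally, the identity $A^{-2}=(\tr A^{-1})A^{-1}-(\det A)^{-1}\iid$ gives $\fd(\cT(M))=\fd(M)/|\det A|$. On compact sets $|\nabla_pv|$ is comparable to $|p|$, and the last assertion follows.
\end{proof}

We need a compactly supported function which equals $q$ near the origin and is almost harmonic. As in the classical counterexample to the $L^\infty$ estimate for the Hessian, it is obtained by averaging over many scales.

\begin{lem}\label{lem:h}
There is a constant $C$ and, for each integer $N\ge1$, an even function $h=h_N\in C_c^\infty(\{|p|<1\})$ on $\R^2$ with the following properties.
\begin{enumerate}
\item[(a)] $h=q$ near $0$, $\;|D^jh|\le C|p|^{2-j}$ for $j\le2$, and $|\Delta h|\le C/N$.
\item[(b)] $h_{12}^2\le\frac CN\min\{1-h_{11},\,1+h_{22}\}$. In particular $h_{11}\le1$ and $h_{22}\ge-1$.
\item[(c)] For any numbers $r_N>0$, every subsequence of $r_N^{-2}h_N(r_Np)$ has a further subsequence which converges in $C^\infty_{\rm loc}(\R^2\setminus\{0\})$ to $sq$ for some $s\in[0,1]$.
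\end{enumerate}
\end{lem}

\begin{proof}
Take an even $\phi\in C_c^\infty(-1,1)$ with $\phi=t^2/2$ near $0$ and $\phi''\le1$. To obtain one, integrate a narrow even bump of height $1$ twice from the origin and multiply by a fixed cutoff. Let $0\le\xi\le1$ be an even compactly supported cutoff with $\xi=1$ on $[-1,1]$ and $\|\phi\|_\infty\|\xi''\|_\infty\le1/2$. Put
\[
H(p)=\phi(p_1)\xi(p_2)-\phi(p_2)\xi(p_1).
\]
If $|p_1|\le1$, then $H_{11}\le\xi(p_2)$ and $H_{12}=\phi'(p_1)\xi'(p_2)$. Moreover $(\xi')^2\le C(1-\xi)$, since $1-\xi\ge0$ has bounded second derivative. If $|p_1|\ge1$, then $H_{11}\le1/2$. In both cases $H_{12}^2\le C(1-H_{11})$. By antisymmetry also $H_{12}^2\le C(1+H_{22})$.

After a quadratic rescaling we may assume that $H$ is supported in $\{|p|<1\}$ and equals $q$ for $|p|\le\nu$, where $\nu\in(0,1)$. Define
\[
h=\frac1N\sum_{j=0}^{N-1}\nu^{2j}H(\nu^{-j}p).
\]
Then $h=q$ for $|p|\le\nu^N$. For $\nu^{j+1}\le|p|\le\nu^j$ and $0\le j<N$ we have $h=\frac jNq+\frac1N\nu^{2j}H(\nu^{-j}p)$. All three properties follow from this formula.
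\end{proof}

\subsection{The building block}

\begin{lem}\label{lem:block}
There are absolute constants $R_0,M_0\ge1$ with the following property. Given $R\ge R_0$, there exist $\eta_0,r_0,C>0$ and smooth axial functions $\Phi=\Phi_\eta$ on $\R^3$, for $0<\eta\le\eta_0$, such that the following holds with $\ell=\eta^{-1}-1$.
\begin{enumerate}
\item[(a)] $\Phi=P$ outside $B_{R_0}$, and $\Phi$ is strongly admissible on $\overline B_R$.
\item[(b)] At each point of $\overline B_{R_0}$, either $D^2\Phi$ is steep or $|D^2\Phi|\le M_0$.
\item[(c)] In $B_{r_0\eta}$ we have $\Phi=\ell q+\eta^{-2}P+\eta E(X/\eta)$, where $E=E_\eta$ is axial and $|D^jE|\le C|X|^{4-j}$ for $0\le j\le4$.
\item[(d)] $\Phi_{11}$ and $-\Phi_{22}$ take values in $[-1,\ell]$. For every $r_1>0$ there is $\kappa>0$, independent of $\eta$, such that both are at most $\ell-\kappa/\eta$ outside $B_{r_1\eta}$.
\end{enumerate}
\end{lem}

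\begin{proof}
Let $D=\{|p|\le1,\ |y|\le\frac16\}$ and $D'=\{|p|\le2,\ |y|\le\frac13\}$. Fix a cutoff $\omega$, even in $p$, which equals $1$ near $D$ and is supported in $D'$. On $[-\frac16,\frac16]$ we have $\re\gamma>24y^2$. We can therefore fix $\chi\in C_c^\infty(-\frac16,\frac16)$ with $0\le\chi\le1$ such that
\[
\alpha:=\re\gamma-\chi\ge24y^2\quad\text{on }[-\tfrac16,\tfrac16],\qquad \alpha=24y^2\quad\text{near }0 .
\]
Let $G=q+(p_1^2-p_2^2)(p_1^4+p_2^4)$. Then $G_{11}=1+30p_1^4-12p_1^2p_2^2+2p_2^4\ge1+c|p|^4$, and similarly $-G_{22}\ge1+c|p|^4$. With $h=h_N$ from Lemma \ref{lem:h}, define the axial function
\[
v_\eta(p,y)=W_\gamma(p,y)-\chi(y)h(p)+\eta\,\omega(p,y)G(p).
\]
We will take $N$ large, then $\eta$ small, and set $\Phi=v_\eta^*-q$.

\medskip
\noindent\emph{Step 1: the transform is defined, and {\rm(b)} holds.} Write $D_p^2v_\eta=\left(\begin{smallmatrix}a_1&a_0\\ a_0&-a_2\end{smallmatrix}\right)$. In $D$,
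\[
a_1=\alpha+\chi(1-h_{11})+\eta G_{11},\qquad a_2=\alpha+\chi(1+h_{22})-\eta G_{22},\qquad a_0=\im\gamma-\chi h_{12}+\eta G_{12}.
\]
We have $a_0^2\le3y^2+3\chi h_{12}^2+C\eta^2$. By Lemma \ref{lem:h}, if $N$ is larger and $\eta$ is smaller than some absolute constants, then in $D$
\begin{equation}\label{eq:a}
a_1,a_2\ge24y^2+\eta(1+c|p|^4),\qquad a_0^2\le\tfrac18\min\{a_1,a_2\},\qquad |a_1-a_2|\le\tfrac18 .
\end{equation}
In $D'\setminus D$ we have $a_1,a_2\ge\frac12$, and outside $D'$ we have $v_\eta=W_\gamma$. Thus $\det D_p^2v_\eta<0$ and Lemma \ref{lem:leg} applies. By \eqref{eq:T},
\begin{equation}\label{eq:inv}
\partial_{11}v_\eta^*=\frac1{a_1+a_0^2/a_2},\qquad -\partial_{22}v_\eta^*=\frac1{a_2+a_0^2/a_1}.
\end{equation}
The $C^2$ norm of $v_\eta$ in $D'$ is bounded independently of $N$ and $\eta$. Hence $\Psi(D')\subset B_{R_0}$ with $R_0$ absolute, and $\Phi=P$ outside $\Psi(D')$. Consider a point of $D'$. If $\min\{a_1,a_2\}\ge\frac14$, then $|D^2\Phi|$ is bounded by an absolute constant, by \eqref{eq:T}. Otherwise the point is in $D$, and by \eqref{eq:a} both denominators in \eqref{eq:inv} are at most $\frac12$. In that case $D^2\Phi$ is steep. This proves (b).

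\medskip
\noindent\emph{Step 2: proof of {\rm(a)}.} The curves $\gamma_s=\gamma-s\chi$, $0\le s\le1$, are immersed, because $\im\gamma'>0$ on $(-1,1)$ and $\gamma_s=\gamma$ outside $(-\frac16,\frac16)$. They are also injective. Indeed, two distinct parameters with the same imaginary part have the form $y$ and $1/y$. If $0<|y|\le\frac16$, then $\re\gamma_s(1/y)=y^2/(1+y^2)<24y^2\le\re\gamma_s(y)$, and if neither parameter is in this range we use that $\gamma$ is injective. Hence every $W_{\gamma_s}$ is admissible on $\R^3$.

We claim that $v_0=W_\gamma-\chi h_N$ is admissible on $\R^2\times[-R,R]$ when $N$ is large. Suppose that admissibility fails for a sequence $N\to\infty$ at points $(p_N,y_N)$ and $(p_N',y_N')$ with $|p_N'|\le|p_N|=:r_N$. Here the two points are taken equal if it is the condition on third derivatives that fails. Near the axis $v_0=W_{\gamma_1}$, so $r_N>0$. Replace $v_0$ by $r_N^{-2}v_0(r_Np,y)$. This changes the Hessians by a fixed congruence, and now $|p_N|=1$. By Lemma \ref{lem:h}(c), a subsequence converges to some $W_{\gamma_s}$ smoothly away from the axis, and we may assume that the points converge.

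If $p_N'$ does not tend to $0$, we contradict Lemma \ref{lem:stab}. If $p_N'\to0$, then by Lemma \ref{lem:h}(a) the Hessians at $(p_N',y_N')$ are bounded and satisfy $\tr A\to0$, $b\to0$, $d\to0$. The Hessians at $(p_N,y_N)$ satisfy $\tr A\to0$ and $|b|\to|\gamma_s'(\lim y_N)|>0$, and $d$ stays bounded. The difference therefore has $\fd>0$ for large $N$, which contradicts \eqref{eq:d}. This proves the claim.

The quotient $\fd(D^2v_0)/|p|^2$ is unchanged by the rescaling above, and for $W_{\gamma_s}$ it equals $|\gamma_s'|^2$. The same compactness argument thus gives $\fd(D^2v_0)\ge c|p|^2$ for $|y|\le R$ and large $N$. We now fix such an $N$. The sets $\Psi^{-1}(\overline B_R)$ lie in a compact subset of $\R^2\times[-R,R]$ which does not depend on $\eta$. By Lemma \ref{lem:stab}, $v_\eta$ is strongly admissible on this set for small $\eta$, and Lemma \ref{lem:leg} gives (a).

\medskip
\noindent\emph{Step 3: proof of {\rm(c)}.} In a neighborhood of the origin which does not depend on $\eta$,
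\begin{equation}\label{eq:core}
\eta^{-1}v_\eta(p,\eta y)=24\eta y^2q(p)+\frac{y}{1+\eta^2y^2}\,p_1p_2+G(p).
\end{equation}
The right-hand side is smooth in $(p,y,\eta)$ up to $\eta=0$, and agrees with $q+P$ to third order at the origin. By the implicit function theorem, its Legendre transform in $p$ is defined in a fixed ball $B_{r_0}$ and has bounded derivatives of every order, uniformly in $\eta$. Its Taylor polynomial of degree three is $q(x)-P(x_1,-x_2,y)=q+P$. Since $\Psi$ is injective, this transform equals $\eta^{-1}v_\eta^*(\eta X)$. This is (c).

\medskip
\noindent\emph{Step 4: proof of {\rm(d)}.} By \eqref{eq:a} and \eqref{eq:inv} we have $0<\partial_{11}v^*_\eta\le1/\eta$ in $\Psi(D)$, and $0<\partial_{11}v_\eta^*\le2$ elsewhere. We may assume $\eta_0\le\frac14$, so the first assertion holds for $\Phi_{11}$. For the second, suppose that $\eta\,\partial_{11}v_\eta^*(X)\to1$ along a sequence of parameters $\eta$ and points $X=\Psi(p,y)$. We must show that $X/\eta\to0$. Eventually $(p,y)\in D$, and by \eqref{eq:inv}
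\[
a_1/\eta\to1,\qquad a_0^2/(\eta a_2)\to0 .
\]
By \eqref{eq:a}, $p\to0$ and $y^2/\eta\to0$. Thus eventually $h=q$ near $p$ and $\alpha(y)=24y^2$, so that $a_2/\eta\to1$ and hence $a_0/\eta\to0$. Since $a_0=\im\gamma(y)+\eta G_{12}(p)$, we obtain $y/\eta\to0$. Finally $x/\eta=\eta^{-1}\nabla_pv_\eta(p,y)\to0$ by \eqref{eq:core}. The argument for $-\Phi_{22}$ is the same.
\end{proof}

\subsection{Iteration}

\begin{lem}\label{lem:stair}
There exist $\eta\in(0,1)$, $\ell>0$, and an axial function $S\in C^\infty(\R^3\setminus\{0\})$, strongly admissible on every compact subset of $\R^3\setminus\{0\}$, such that
\begin{equation}\label{eq:S}
S(\eta^2X)=\eta^4\big(S(X)+\ell q(X)\big).
\end{equation}
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:block} with $R=2R_0+8M_0$, and take $\eta$ small. First we remove the error term in (c) near the origin. Let $\tilde E=(1-\varphi(|X|/(R\eta)))E$, and let $\tilde\Phi$ be obtained from $\Phi$ by replacing $E$ with $\tilde E$ in (c). Then $\tilde\Phi=\Phi$ outside $B_{2R\eta^2}$, $|D^2(\tilde\Phi-\Phi)|\le C\eta$, and
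\begin{equation}\label{eq:inner}
\tilde\Phi=\ell q+\eta^{-2}P\qquad\text{in }B_{R\eta^2}.
\end{equation}
The function $\tilde E$ is axial, and $|D^j\tilde E|\le C|X|^{4-j}$ for $j\le4$ with $C$ independent of $\eta$.

The matrix $D^2P(X)$ is linear in $X$ and traceless, with Frobenius norm $\sqrt2|X|$. Hence $\mu(D^2P(X))\ge|X|/2$. Choose $r_1<r_0$, independent of $\eta$, so that $D^2\tilde E$ has Lipschitz constant at most $\frac14$ in $B_{r_1}$. Then
\begin{equation}\label{eq:near}
\mu\big(D^2\tilde\Phi(X)-D^2\tilde\Phi(Y)\big)\ge\frac{|X-Y|}{4\eta^2}\qquad\text{for }X,Y\in B_{r_1\eta}.
\end{equation}
The blocks of $D^2(P+\tilde E)$ satisfy $b=(x_2,x_1)+O(|X||x|)$, $d=O(|x|^2)$, and $\tr A=O(|X|^2)$. After decreasing $r_1$ we therefore also have $\fd(D^2\tilde\Phi)\ge c|x|^2$ in $B_{r_1\eta}$. By Lemma \ref{lem:block}(d),
\begin{equation}\label{eq:far}
\mu\big(D^2\tilde\Phi(Y)-\ell J\big)\ge\kappa/\eta\qquad\text{for }Y\notin B_{r_1\eta}.
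\end{equation}

For small $\eta$ we deduce the following facts.
\begin{enumerate}
\item[(i)] $\tilde\Phi$ is strongly admissible on $\overline B_R$. Indeed, pairs of points in $B_{r_1\eta}$ are covered by \eqref{eq:near}, and pairs outside $B_{2R\eta^2}$ by Lemma \ref{lem:block}(a). The remaining pairs are covered by \eqref{eq:far}, because $|D^2\tilde\Phi-\ell J|\le C$ in $B_{2R\eta^2}$.
\item[(ii)] $\tilde\Phi_{11}$ and $-\tilde\Phi_{22}$ take values in $[-1,\ell+\frac12]$. At each point of $\overline B_{R_0}$, either $D^2\tilde\Phi$ is steep or $|D^2\tilde\Phi|\le M_0$. This follows from Lemma \ref{lem:block}(b),(d), since $D^2\tilde\Phi$ is steep in $B_{2R\eta^2}$.
\item[(iii)] $\mu(D^2\tilde\Phi(Y)-\ell J)\ge2M_0$ for $|Y|\ge R\eta^2$. This follows from \eqref{eq:near} with $X=0$ and from \eqref{eq:far}.
\end{enumerate}

Let $Tf(X)=\eta^4f(X/\eta^2)$, so that $TP=\eta^{-2}P$. In $B_R\setminus\{0\}$ define
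\[
S=P+\sum_{j\ge0}T^j(\tilde\Phi-P).
\]
The $j$-th term vanishes outside $B_{R_0\eta^{2j}}$. Hence $S$ is smooth and axial, and $S=\tilde\Phi$ outside $B_{R_0\eta^2}$. By \eqref{eq:inner} we have $S=\ell q+TS$ in $B_{R\eta^2}\setminus\{0\}$. This is \eqref{eq:S} for $X\in B_R\setminus\{0\}$, and we use \eqref{eq:S} to extend $S$ to $\R^3\setminus\{0\}$. Note that
\begin{equation}\label{eq:shift}
D^2S(\eta^2X)=D^2S(X)+\ell J .
\end{equation}
Since $\ell\ge2$, (ii) and \eqref{eq:shift} show that $D^2S$ is steep in $\overline B_{R_0\eta^2}\setminus\{0\}$. Thus at each point of $\overline B_{R_0}\setminus\{0\}$, either $D^2S$ is steep or $|D^2S|\le M_0$.

The pointwise conditions in the definition of strong admissibility follow from (i) and \eqref{eq:shift}. It remains to show that $D^2S(X)-D^2S(Y)$ is indefinite for $X\neq Y$. By \eqref{eq:shift} we may assume that $|X|\le|Y|$ and $R\eta^2\le|Y|<R$. If $|X|>R_0\eta^2$, we apply (i). Otherwise
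\[
D^2S(X)-D^2S(Y)=M-\big(D^2\tilde\Phi(Y)-\ell J\big),\qquad M=D^2S(X/\eta^2).
\]
If $|M|\le M_0$, this matrix is indefinite by (iii). If $M$ is steep, then by (ii) its first diagonal entry is at least $\frac12$ and its second is at most $-\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
Let $S$ be as in Lemma \ref{lem:stair} and let $t(X)=\log|X|/\log\eta^2$, so that $t(\eta^2X)=t(X)+1$. By \eqref{eq:S}, the axial function $S_0=S-\ell\,t\,q$ satisfies $S_0(\eta^2X)=\eta^4S_0(X)$. Let $m$ be a large integer, and let $O_s$ denote the rotation about the axis by the angle $\pi s/m$. Define
\[
w(X)=\ell\int_0^{t(X)}q(O_sX)\,ds+S_0\big(O_{t(X)}X\big).
\]
This function is smooth in $\R^3\setminus\{0\}$. It is axial, because $q$ and $S_0$ are axial and $t$ is even in $x$. The integral of $q(O_sX)$ over an interval of length $m$ vanishes, and $S_0\circ O_m=S_0$. Hence $w$ is self-similar with $\rho=\eta^{2m}$. Moreover,
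\begin{equation}\label{eq:spiral}
\eta^{-4}w(\eta^2O_{-1}X)=w(X)+\ell\int_{-1}^0q(O_sX)\,ds,
\end{equation}
and the last term is a harmonic quadratic polynomial in $x$.

Differentiating the definition of $w$, we find
\[
\big|D^2w(X)-\ell\,\Gamma(t(X))\big|\le C,\qquad \Gamma(t)=\int_0^tD^2(q\circ O_s)\,ds,
\]
where $C$ does not depend on $m$ or $X$. The matrices $\Gamma(t)$ have the form $\diag(J_z,0)$, and for $|t-t'|\le m/2$
\[
\mu\big(\Gamma(t)-\Gamma(t')\big)=\Big|\int_{t'}^te^{2\pi is/m}\,ds\Big|=\frac m\pi\Big|\sin\frac{\pi(t-t')}m\Big|\ge\frac2\pi|t-t'| .
\]
Hence there is $T_0$, independent of $m$, such that $D^2w(X)-D^2w(Y)$ is indefinite whenever $T_0\le|t(X)-t(Y)|\le m/2$.

On the other hand, $w\to S$ in $C^\infty_{\rm loc}(\R^3\setminus\{0\})$ as $m\to\infty$. By Lemma \ref{lem:stab} we can fix $m$ so that $w$ is strongly admissible on $\{|t|\le T_0+1\}$. By \eqref{eq:spiral}, the map $X\mapsto\eta^2O_{-1}X$ changes $D^2w$ by a fixed rotation about the axis and by a constant matrix $\diag(J_z,0)$. Neither operation affects $\fd$ or the indefiniteness of differences. It follows that \eqref{eq:dw} holds, that $\partial_eD^2w$ is indefinite everywhere for $e\ne0$, and that $D^2w(X)-D^2w(Y)$ is indefinite whenever $X\neq Y$ and $|t(X)-t(Y)|\le T_0$. Any two points of $\mathbb T_\rho$ have representatives with $|t(X)-t(Y)|\le m/2$. Therefore $w$ is admissible on $\mathbb T_\rho$.
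\end{proof}

\end{document}
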